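# Pinned distances and intervals of distances above dimension $d/2+o(1)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E\subset\mathbb R^d$ be compact, with $d$ large. We prove that $E$ has a pinned distance set of positive measure if $\dim E>d/2+C/\sqrt d$, and that its distance set contains an interval if $\dim E>d/2+C/\log d$. The previous thresholds were about $d/2+1/4$ and $d/2+1/2$. We also prove that Mattila's integral converges for every Frostman measure of exponent greater than $d/2$, which is the sharp threshold. The main tool is a sum-product estimate whose strength grows linearly with $d$.

## 1. Introduction

For a compact set $E\subset\mathbb R^d$ put
$$\Delta(E)=\{|x-y|:x,y\in E\},\qquad \Delta_x(E)=\{|x-y|:y\in E\},$$
and write $\dim$ for Hausdorff dimension. Call a measure $\mu$ *$\alpha$-Frostman* if it is supported in the closed unit ball and $\mu(B(x,r))\le r^\alpha$ for all $x$ and $r$.

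Falconer [6] showed that $\Delta(E)$ can be null when $\dim E<d/2$. He conjectured that it has positive measure when $\dim E>d/2$. This was recently proved by OpenAI [18]; see also [2, 11]. Three stronger forms of the problem have remained open, and in each the best known threshold stays bounded away from $d/2$.

* **Pinned distances.** Peres and Schlag [19] proved that the pins $x$ with $|\Delta_x(E)|=0$ have dimension at most $d+1-\dim E$. Iosevich, Taylor and Uriarte-Tuero [12] extended this to variable coefficients and to chains. Following Liu [14], the best thresholds for finding a good pin in $E$ are $5/4$ in the plane (Guth, Iosevich, Ou and Wang [9]) and $\frac d2+\frac14-\frac1{8d+4}$ for $d\ge3$ (Du, Ou, Ren and Zhang [3]). See [7] for results under regularity assumptions.
* **Intervals.** Mattila and Sjölin [17] proved in 1999 that $\Delta(E)$ contains an interval if $\dim E>\frac{d+1}2$. To my knowledge this has not been improved in any dimension.
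* **Mattila's integral.** Mattila [16] proposed proving Falconer's conjecture by showing that the distance measure of a Frostman measure is square integrable. This is known for $\alpha>\frac d2+\frac14+\frac1{8d-4}$ (Du and Zhang [4]). In the plane it can fail for $\alpha<4/3$ [9]. The proofs in [18, 2] estimate modified measures instead, and [2] obtains a density in $L^p$ for some $p>1$.

We settle the first two problems asymptotically as $d\to\infty$, and the third exactly for all large $d$. Throughout, $C$ and $c$ denote positive **absolute** constants, which may change from line to line.

**Theorem 1.** *Let $d\ge C$ and let $E\subset\mathbb R^d$ be compact.*

*(a) Suppose $\dim E>\frac d2+\frac C{\sqrt d}$, and put $s=\min(\dim E,\frac d2+1)$. Then*
$$\dim\{x\in\mathbb R^d:|\Delta_x(E)|=0\}\le d-s+\frac C{\sqrt d}.$$
*In particular $|\Delta_x(E)|>0$ for some $x\in E$. For every $n$, the same holds for the pinned chain sets*
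$$\{(|x-x_1|,|x_1-x_2|,\dots,|x_{n-1}-x_n|):x_i\in E\}\subset\mathbb R^n.$$

*(b) If $\dim E>\frac d2+\frac C{\log d}$, then $\Delta(E)$ contains an interval.*

**Theorem 2.** *Let $d\ge C$, and let $\mu$ be $\alpha$-Frostman with $\alpha>d/2$. Then the image of $\mu\times\mu$ under $|x-y|$ has a density $\delta\in L^{c\log d}$, and Mattila's integral is finite:*
$$\int_0^\infty\delta(t)^2\,t^{1-d}\,dt<\infty.$$

**Theorem 3.** *Let $d\ge C$, and let $\mu$ be $\alpha$-Frostman with $|\alpha-d/2|\le1$. Then for $R\ge1$,*
$$\int_{S^{d-1}}|\hat\mu(R\omega)|^2\,d\omega\lesssim R^{-\alpha+C/\log d}.$$

No decay exponent larger than $\alpha$ is possible in Theorem 3, and some loss is necessary when $\alpha>d/2$ [15]. At $\alpha=d/2$ the best previous exponent was Mattila's $\alpha-\frac12$ [16].

Theorem 2 gives an independent proof of Falconer's conjecture in large dimensions. It uses no projection theorem, incidence estimate or decoupling inequality.

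We do not reach exactly $d/2$ in Theorem 1. The constants are effective but large, so the results say nothing in low dimensions.

**Method.** The Fourier transform of the squared distance is a Schrödinger propagator. A wave that lies on a $d/2$-dimensional set at two different times nearly extremizes the uncertainty principle, so these sets contain approximate groups. Dyatlov and Zahl [5] use additive energy in a related way. The key point, Proposition 3.3, is that an approximate group with doubling constant $L$ can recur at only $L^{C/d}$ times. The factor $1/d$ absorbs the polynomial losses of additive combinatorics.

**Notation.** We write $|A|$ for Lebesgue measure and $\mathcal Ff(\xi)=\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $d$ and on other fixed parameters. For a symmetric matrix $H$, we write $\|H\|_{\rm tr}$ for the trace norm and $H_\pm\succeq0$ for the positive and negative parts.

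## 2. Gaussian profiles

All random vectors in this section take values in $\mathbb R^d$ and have finite second moment. We write $h$ for differential entropy and $I$ for mutual information. Let $G$ be a standard Gaussian vector independent of the others. For $u\in\mathbb R$ define
$$M_{X|Z}(u)=e^{-2u}\,\mathbb E\operatorname{Cov}(X\mid X+e^uG,Z)=\mathbb E\operatorname{Cov}(G\mid X+e^uG,Z).$$
We write $M_X$ when there is no $Z$. This matrix records the directions in which $X$ is spread out at scale $e^u$. From the definition,
$$0\preceq M_{X|Z}\preceq M_X\preceq\mathrm{Id},\qquad M_{\lambda X+Z|Z}(u)=M_{X|Z}(u-\log|\lambda|).\tag{2.1}$$

We use two standard facts [20, 8]. First, $\mathrm{Id}-M_X(u)$, the covariance of $\mathbb E[G\mid X+e^uG]$, equals $e^{2u}$ times the Fisher information matrix of $X+e^uG$. Second, de Bruijn's identity gives
$$\int_v^\infty\operatorname{tr}M_{X|Z}(u)\,du=I(X;X+e^vG\mid Z).\tag{2.2}$$
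For a matrix-valued function $P$ put $\|P\|_*=\int_{\mathbb R}\|P(u)\|_{\rm tr}\,du$.

**Lemma 2.1.** *We have $\|M_X-M_{X|Z}\|_*\le I(X;Z)$. If $X,Y$ are independent and $h(X)$ is finite, then*
$$\|M_{X-Y}-M_X\|_*\le h(X-Y)-h(X).$$
*If $h(Y)$ is also finite, then $\|M_X-M_Y\|_*\le2h(X-Y)-h(X)-h(Y)$.*

*Proof.* The matrix $M_X-M_{X|Z}$ is positive semidefinite. By (2.2) and the chain rule, the integral of its trace over $[v,\infty)$ is $I(Z;X+e^vG)\le I(Z;X)$. Applying this to $X-Y$ conditioned on $Y$ gives the second claim. The third follows from the triangle inequality. ∎

The next lemma says that if $X$ has small doubling, then $M_X$ is close to a slowly varying orthogonal projection. It is a dimension-free analogue of Hochman's inverse theorem [10]. Gaussian smoothing plays a related role in Kittle's work [13].

**Lemma 2.2.** *Let $X'$ be an independent copy of $X$, and let $\kappa=h(X-X')-h(X)$ be finite. Then*
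$$\int\operatorname{tr}(M_X-M_X^2)\,du\le12\kappa,\qquad\|M_X(\cdot+\theta)-M_X\|_*\le8e^{2|\theta|}\kappa.$$

*Proof.* Put $J=\mathrm{Id}-M_X$ and $\gamma=\operatorname{tr}(M_{X-X'}-M_X)\ge0$. Then $\int\gamma\le\kappa$. Fix $u$ and let
$$\Psi=\mathbb E[G\mid X+e^uG],\quad\Psi'=\mathbb E[G\mid-X'+e^uG],\quad\Phi=\mathbb E[G\mid X-X'+e^uG].$$
The vector $\Phi$ is a conditional expectation of both $\Psi$ and $\Psi'$, so $\mathbb E|\Psi-\Phi|^2=\mathbb E|\Psi'-\Phi|^2=\gamma(u)$. Let $\bar\Psi=\mathbb E[\Psi\mid G]=\mathbb E[\Psi\mid G,X']$. Since $\Psi'$ is a function of $(G,X')$,
$$\mathbb E|\Psi-\bar\Psi|^2\le\mathbb E|\Psi-\Psi'|^2\le4\gamma(u).$$

For each value of $X$, expand $\Psi=\sum_n\Psi_n$ into Hermite components of degree $n$ in $G$. Put $W_n=\mathbb E\Psi_n\Psi_n^T$, so that $J(u)=\sum_nW_n$. The components of $\bar\Psi$ of degrees $0$ and $1$ are $\mathbb E\Psi=0$ and $\mathbb E[\Psi G^T]G=J(u)G$. The parts of $\mathbb E|\Psi-\bar\Psi|^2$ in these two degrees therefore give
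$$\operatorname{tr}W_0+\big(\operatorname{tr}W_1-\operatorname{tr}J(u)^2\big)\le4\gamma(u),\tag{2.3}$$
and both summands are nonnegative.

Let $\theta>0$ and $\lambda=e^{-\theta}$. Put $G'=\lambda G+\sqrt{1-\lambda^2}\,G''$, where $G''$ is another independent standard Gaussian. Then $Y=X+e^{u+\theta}G'$ is a function of $X+e^uG$ and $G''$, so
$$\lambda\,\mathbb E[G'\mid Y]=\mathbb E[G\mid Y]=\mathbb E[\Psi\mid Y].$$
Since $Y$ is also a function of $(X,G')$, Jensen's inequality and Mehler's formula give
$$J(u+\theta)\preceq\lambda^{-2}\operatorname{Cov}\big(\mathbb E[\Psi\mid X,G']\big)=\sum_n\lambda^{2n-2}W_n.\tag{2.4}$$

For $\lambda^2=1/2$, (2.3) and (2.4) yield
$$\operatorname{tr}J(u+\theta)\le\tfrac12\operatorname{tr}J(u)+\tfrac32\operatorname{tr}W_0+\tfrac12\operatorname{tr}W_1\le\tfrac12\operatorname{tr}\big(J(u)+J(u)^2\big)+6\gamma(u).$$
Equivalently,
$$\tfrac12\operatorname{tr}\big(J(u)-J(u)^2\big)\le\operatorname{tr}\big(J(u)-J(u+\theta)\big)+6\gamma(u).$$
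For general $\theta>0$, (2.4) gives $J(u+\theta)-J(u)\preceq e^{2\theta}W_0$, and hence
$$\|J(u+\theta)-J(u)\|_{\rm tr}\le\operatorname{tr}\big(J(u)-J(u+\theta)\big)+8e^{2\theta}\gamma(u).$$
Integrate the last two inequalities over $[a,b]$. The first term on the right contributes at most $\int_b^{b+\theta}\operatorname{tr}M_X$, which tends to $0$ as $b\to\infty$. Since $J-J^2=M_X-M_X^2$, the lemma follows. ∎

The last lemma of this section is a stability version of the entropic uncertainty principle. It rests on Stam's observation [20] that Fisher information in position is bounded by variance in momentum.

**Lemma 2.3.** *Let $X$ and $\Xi$ have bounded densities $|\psi|^2$ and $|\hat\psi|^2$. Then*
$$\int\|M_X(-u-\log4\pi)+M_\Xi(u)-\mathrm{Id}\|_{\rm tr}\,du\le h(X)+h(\Xi).$$

*Proof.* Put $\tau=e^u$ and $\sigma=1/(4\pi\tau)$, and let $g$ be the density of $\tau G$. For $z\in\mathbb R^d$ define $\psi_z$ by $\hat\psi_z(\xi)=\hat\psi(\xi)g(z-\xi)^{1/2}$. The Fourier transform of $p=\int|\psi_z|^2dz$ is that of $|\psi|^2$ multiplied by $e^{-|\xi|^2/(8\tau^2)}$. So $p$ is the density of $X+\sigma G$.

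For a unit vector $v$ and a real function $m$,
$$\partial_vp=2\operatorname{Re}\int\overline{\psi_z}\,(\partial_v-2\pi i\,m(z))\psi_z\,dz.$$
By Cauchy–Schwarz and Plancherel,
$$\sigma^2\int\frac{|\partial_vp|^2}p\le16\pi^2\sigma^2\,\mathbb E\big(v\cdot\Xi-m(\Xi+\tau G)\big)^2.$$
Minimizing over $m$ gives $\mathrm{Id}-M_X(\log\sigma)\preceq M_\Xi(u)$.

The matrix in the statement is therefore positive semidefinite. By (2.2), the integral of its trace over $[-b,b]$ is at most
$$h\big(X+e^{-b}G/4\pi\big)+h(\Xi+e^{-b}G)-d\log(e/2).$$
Let $b\to\infty$. Entropy is upper semicontinuous when the laws and the second moments converge, which gives the claim. ∎

## 3. A sum-product estimate with gain $1/d$

In Sections 3–5 we fix $d\ge2$ and $\varepsilon>0$. We take $R$ large in terms of these, let $L\ge R^\varepsilon$, and put $k=\log L$. Any factor $O(1)$, $(\log L)^{O(1)}$ or $R^{o(1)}$ is then at most $L^{1/d}$. We often apply a statement with $L^C$ in place of $L$.

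A *grid set* is a nonempty subset of $B(0,2)$ that is a union of half-open cubes from the standard grid of side $1/R$. A grid set $A$ is *$L$-thin* if
$$|A\cap B(x,r)|\le L(r/R)^{d/2}\qquad\text{for all }x\text{ and all }r\ge1/R.$$
It has *doubling $L$* if $|A-A|\le L|A|$.

We use Ruzsa's inequality
$$|U-V|\,|W|\le|U-W|\,|W-V|,\tag{3.1}$$
which holds because $1_{U-W}*1_{W-V}\ge|W|$ on $U-V$.

Write $\mathsf E(A)=\int|\hat1_A|^4$. Cauchy–Schwarz gives $\mathsf E(A)\ge|A|^4/|A-A|$. We also use two standard theorems [21], applied to the set of corners of the cubes of a grid set $A$.

* *Plünnecke–Ruzsa.* If $A$ has doubling $L$, then $|A+A-A|\le L^C|A|$.
* *Balog–Szemerédi–Gowers.* If $\mathsf E(A)\ge|A|^3/L$, then $A$ contains a grid set of measure at least $L^{-C}|A|$ with doubling $L^C$.

### Dual pairs

For Borel sets $A,\Omega$ of finite positive measure put
$$\lambda(A,\Omega)=\|1_\Omega\mathcal F1_A\|_{L^2\to L^2},\qquad b(A,\Omega)=\sup_{|f|,|g|\le1}\frac{\big|\int_A\int_\Omega f(x)g(\xi)e^{2\pi ix\cdot\xi}\,d\xi\,dx\big|}{|A||\Omega|}.$$
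Both quantities are symmetric in their arguments. Call $(A,\Omega)$ *$L$-dual* if $\lambda(A,\Omega)\ge1/L$ and $|A||\Omega|\le L$. In that case
$$|A||\Omega|\ge L^{-2},\qquad b(A,\Omega)\ge L^{-5}.\tag{3.2}$$
Indeed, $\lambda=\lambda(A,\Omega)$ is at most the Hilbert–Schmidt norm $(|A||\Omega|)^{1/2}$. The two normalized top singular functions are bounded pointwise by $|\Omega|^{1/2}/\lambda$ and $|A|^{1/2}/\lambda$, which gives $b\ge\lambda^3(|A||\Omega|)^{-3/2}$.

**Lemma 3.1.** *With $b_i=b(A_i,\Omega_i)$,*
$$\sup_z|A_1\cap(A_2+z)|\ge b_1^2b_2^2\,\frac{|A_1||\Omega_1||A_2||\Omega_2|}{|\Omega_1-\Omega_2|}.$$
*If both pairs are $L$-dual, the right side is at least $L^{-24}/|\Omega_1-\Omega_2|$.*

*Proof.* Choose $f_i$ with $|f_i|\le1_{A_i}/|A_i|$ and $\int_{\Omega_i}|\hat f_i|^2\ge b_i^2|\Omega_i|$, up to an arbitrarily small error. Then
$$\int_{\Omega_2-\Omega_1}\int_{\mathbb R^d}|\hat f_1(\xi)|^2|\hat f_2(\xi+\zeta)|^2\,d\xi\,d\zeta\ge b_1^2b_2^2|\Omega_1||\Omega_2|.$$
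By Plancherel, the inner integral is at most $\|p\|_2^2\le\|p\|_\infty$, where $p$ is the probability density $1_{A_1}*1_{-A_2}/(|A_1||A_2|)$. ∎

### Counting reflections

The next lemma bounds the number of reflections $l\mapsto n-l$ under which a sequence of matrices can approximately change sign. It is in the spirit of Mann's theorem on sums of sets of integers.

**Lemma 3.2.** *Let $K_0,\dots,K_N$ be symmetric $d\times d$ matrices, with $N\ge2$. Let $\mathcal N$ be a set of even integers in $[0,N]$, let $\omega\ge0$, and let $0=\mathcal E(0)\le\dots\le\mathcal E(N+1)\le\kappa$. Suppose that:*

1. *$\sum_{l<m}\operatorname{tr}K_l\le\kappa$ for all $m\le N+1$;*
2. *$\sum_l(d/2-\|K_l\|_{\rm tr})_+\le\kappa$;*
3. *for $n\in\mathcal N$ and integers $0\le a\le n/2$,*
$$\sum_{l=a}^{n-a}\operatorname{tr}(K_l+K_{n-l})_-\le\mathcal E(n-a+1)-\mathcal E(a)+\omega.$$

*Then $\#\mathcal N\le1+C(\kappa+\omega\log N)/d$.*

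*Proof.* Put $F(m)=\sum_{l<m}\operatorname{tr}K_l+\mathcal E(m)$ and $F^*(y)=\max\{F(m):0\le m\le\min(y,N+1)\}$. The function $F^*$ is nondecreasing and takes values in $[0,2\kappa]$.

Fix $x=(3/2)^i\in[1,N]$. Let $\mathcal N_x=\mathcal N\cap[x,3x/2)$ and $q=\#\mathcal N_x$. Choose $a\le x/4$ with $F(a)=F^*(x/4)$. Since $\|H\|_{\rm tr}=\operatorname{tr}H+2\operatorname{tr}H_-$, every $n\in\mathcal N_x$ satisfies
$$\sum_{l=a}^{n-a}\|K_l+K_{n-l}\|_{\rm tr}\le2\big(F(n-a+1)-F(a)\big)+2\omega\le\delta_x,\tag{3.3}$$
where $\delta_x=2(F^*(3x)-F^*(x/4))+2\omega$.

Given $n_1,n_2,n_3\in\mathcal N_x$, solve
$$l_2+l_3=n_1,\qquad l_1+l_3=n_2,\qquad l_1+l_2=n_3.$$
The $l_i$ are integers in $(x/4,x)$, and
$$2K_{l_1}=(K_{l_1}+K_{l_2})+(K_{l_1}+K_{l_3})-(K_{l_2}+K_{l_3}).$$
Take trace norms and sum over the $q^3$ triples. When two of the $n_j$ are fixed, each $l_i$ is an injective function of the third. So by (3.3) the right side sums to at most $3q^2\delta_x$. The left side sums to at least $dq^3-2q^2\kappa_x$, where $\kappa_x$ is the part of the sum in hypothesis 2 with $x/4<l<x$.

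Hence $dq\le3\delta_x+2\kappa_x$. Sum over $x$, using the bounded overlap of the intervals $[x/4,3x]$. ∎

### The main estimate

Call $(A,\Omega)$ an *$L$-structured pair* if the following hold:

* $A$ is a grid set with doubling $L$;
* $\Omega=\rho_0Q$, where $\rho_0\in[R,2R]$ and $Q$ is an $L$-thin grid set with doubling $L$;
* $(A,\Omega)$ is $L$-dual.

Thinness of $Q$ gives
$$|\Omega\cap B(\xi,\tau)|\lesssim L\tau^{d/2}\qquad(\tau\ge1).\tag{3.4}$$

**Proposition 3.3.** *If $(A,\Omega)$ is an $L$-structured pair, then the set*
$$T=\{t\in\mathbb Z:|t|\le R,\ |\Omega-tA|\le L|\Omega|\}$$
*has at most $L^{C/d}$ elements.*

*Proof.* The claim is trivial if $L>R^d$, so assume $L\le R^d$. Let $X$ and $\Xi$ be independent and uniform on $A$ and $\Omega$. Put $M=M_\Xi$. Lemma 2.2 applies to both vectors with $\kappa\le k$.

**Step 1: the two profiles are complementary.** We show that
$$\int\|M_X(-u)+M(u)-\mathrm{Id}\|_{\rm tr}\,du\le Ck.\tag{3.5}$$
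Let $\psi=\mathsf E(A)^{-1/2}\,1_A*1_{-A}$. Let $X_0$ and $\Xi_0$ have densities $|\psi|^2$ and $|\hat\psi|^2$, independently of $X$ and $\Xi$. These densities are at most $L/|A|$ and $L|A|$, so
$$h(X_0)\ge\log|A|-k,\qquad h(\Xi_0)\ge\log|\Omega|-2k.$$
Since $|\hat1_A(\xi)|\le|A|\prod_i\min(1,R/|\xi_i|)$, we have $\mathbb E|\Xi_0|^2\le R^{O(1)}$. We claim that
$$h(X_0-X)\le\log|A|+Ck,\qquad h(\Xi_0-\Xi)\le\log|\Omega|+Ck.\tag{3.6}$$
The first bound follows from Plünnecke–Ruzsa.

For the second, let $\Gamma=\{|\hat1_A|\ge L^{-2}|A|\}$. By Plancherel, $|\Gamma|\le L^4/|A|$ and $\mathbb P(\Xi_0\notin\Gamma)\le L^{-3}$. Every $\Gamma'\subset\Gamma$ of positive measure has $b(\Gamma',A)\ge L^{-2}$. By Lemma 3.1 for the pairs $(\Gamma',A)$ and $(\Omega,A)$, some translate of $\Omega$ covers a proportion $L^{-17}$ of $\Gamma'$. Choosing translates greedily, $\lceil L^{18}\rceil$ of them cover all but a proportion $e^{-L}$ of $\Gamma$.

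So outside an event of probability $p\le1/L$, the vector $\Xi_0-\Xi$ lies in a fixed set of measure at most $L^C|\Omega|$. Conditioning on whether this event occurs lowers the entropy by at most $\log2$. By the second moment bound, the exceptional event contributes at most $\frac{pd}2\log(R^{O(1)}/p)=o(1)$. Since $|\Omega|\ge1$, this proves (3.6).

Lemma 2.1 now gives $\|M_{X_0}-M_X\|_*+\|M_{\Xi_0}-M\|_*\le Ck$. Also $h(X_0)+h(\Xi_0)\le Ck$, by (3.6) and $|A||\Omega|\le L$. Apply Lemma 2.3, and remove the shift by $\log4\pi$ using Lemma 2.2. This gives (3.5).

**Step 2: differences of elements of $T$ give reflections.** For $t\in T$ let $Z_t=\Xi-tX$. Then $I(X;Z_t)=h(Z_t)-h(\Xi)\le k$. Define
$$\begin{aligned}\epsilon_t(u)={}&\|M_{X|Z_t}(-u)+M(u)-\mathrm{Id}\|_{\rm tr}+\|M_{Z_t}(u)-M(u)\|_{\rm tr}\\&+\int_{-2}^2\|M(u+\theta)-M(u)\|_{\rm tr}\,d\theta.\end{aligned}$$
By (3.5) and Lemmas 2.1 and 2.2, $\int\epsilon_t\le Ck$.

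Let $t\ne t'$ belong to $T$, and put $j=\log|t-t'|$. Since $Z_{t'}=(t-t')X+Z_t$, (2.1) gives
$$M_{Z_{t'}}(j-u)\succeq M_{Z_{t'}|Z_t}(j-u)=M_{X|Z_t}(-u).\tag{3.7}$$
Put $K=M-\frac12\mathrm{Id}$. By (3.7), the matrix $K(u)+K(j-u)$ is positive semidefinite up to an error whose trace norm is at most the first term of $\epsilon_t(u)$ plus the second term of $\epsilon_{t'}(j-u)$.

Now put
$$K_l=\int_l^{l+1}K,\qquad w_t(l)=\int_{l-1}^{l+2}\epsilon_t,\qquad n=n(t,t')=2\lfloor j/2\rfloor.$$
Integrate over $u\in[l,l+1]$. The third term of $\epsilon_{t'}$ pays for replacing $\int_l^{l+1}K(j-u)\,du$ by $K_{n-l}$. We obtain
$$\operatorname{tr}(K_l+K_{n-l})_-\le w_t(l)+w_{t'}(n-l).\tag{3.8}$$

**Step 3: applying Lemma 3.2.** Let $N=\lceil\log2R\rceil$. For each $t\in T$, the function
$$m\mapsto\Big\lfloor N^{-1/2}\sum_{0\le l<m}w_t(l)\Big\rfloor,\qquad0\le m\le N+1,$$
is nondecreasing and bounded by $Cd\sqrt N$. There are at most $(N+2)^{Cd\sqrt N}=R^{o(1)}$ such functions. Choose $T'\subset T$ on which this function is the same, with $\#T\le R^{o(1)}\#T'$.

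Let $\mathcal N=\{n(t,t'):t,t'\in T',\ t\ne t'\}$. Fix $t_0\in T'$ and put $\mathcal E(m)=2\sum_{0\le l<m}w_{t_0}(l)$. We check the hypotheses of Lemma 3.2 with $\kappa=Ck$ and $\omega=4\sqrt N$.

Hypothesis 3 follows from (3.8) and the choice of $T'$.

For hypothesis 2, the eigenvalues of $M$ lie in $[0,1]$, so $\|K\|_{\rm tr}\ge d/2-2\operatorname{tr}(M-M^2)$. Moreover $\|K(u)-K_l\|_{\rm tr}\le\epsilon_{t_0}(u)$ for $u\in[l,l+1]$. Integrate and use Lemma 2.2.

For hypothesis 1, (2.2) gives
$$\sum_{0\le l<m}\operatorname{tr}K_l=h(\Xi+G)-h(\Xi+e^mG)+dm/2.$$
The set $\Omega$ consists of at most $|\Omega|$ cubes of side at most $2$, so $h(\Xi+G)\le\log|\Omega|+O(1)$. By (3.4), the density of $\Xi+e^mG$ is $\lesssim Le^{-dm/2}/|\Omega|$. The displayed sum is therefore at most $k+O(1)$.

Lemma 3.2 gives $\#\mathcal N\le Ck/d$.

Finally, $\#T'\le8^{\#\mathcal N}$. To see this, let $n=\max\mathcal N$. The diameter of $T'$ is less than $e^{n+2}$, so $T'$ is covered by eight half-open intervals of length $e^n$. The label $n$ does not occur within any one of them, and induction applies. Hence $\#T\le L^{C/d}$. ∎

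## 4. Dispersion from one structured set

Put $e_\rho(x)=e^{\pi i\rho|x|^2}$. For $\rho>0$ define the unitary operator
$$U_\rho f(y)=\rho^{d/2}\int e_\rho(x-y)f(x)\,dx=\rho^{d/2}e_\rho(y)\,\widehat{e_\rho f}(\rho y).$$
Then $\|1_\Sigma U_\rho f\|_2=\|1_{\rho\Sigma}\widehat{e_\rho f}\|_2$ and $\|1_\Sigma U_\rho1_A\|=\lambda(A,\rho\Sigma)$. Since $U_\rho^*g=\overline{U_\rho\bar g}$, our estimates also hold for $U_\rho^*$.

In Sections 4 and 5, $\mathcal R$ is a subset of $[R,2R]$ with at most $L$ elements, all of whose differences are integers.

**Proposition 4.1.** *Let $(A,\Omega)$ be an $L$-structured pair. Suppose that $A$ and the Borel sets $\Sigma_\rho$, $\rho\in\mathcal R$, have measure at most $LR^{-d/2}$. Then*
$$\sum_{\rho\in\mathcal R}\|1_{\Sigma_\rho}U_\rho f\|_2^2\le L^{C/d}\|f\|_2^2\qquad\text{for all }f\in L^2(A).$$

*Proof.* Suppose $W\subset\rho\Sigma_\rho$ and $\lambda(A,W)\ge1/L$. Then $(W,A)$ is $L^3$-dual. By Lemma 3.1 for $(W,A)$ and $(\Omega,A)$, some translate of $\Omega$ covers a part of $W$ of measure at least $L^{-C}R^{d/2}$.

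Remove such parts from $\rho\Sigma_\rho$ for as long as the remainder $W$ satisfies $\lambda(A,W)\ge1/L$. The removed set $W_\rho$ lies in $L^C$ translates of $\Omega$. The remainders together contribute at most $\|f\|_2^2/L$ to the sum.

Fix $\chi\in C_c^\infty(B(0,3))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,2)$. Let $V_\rho=1_{W_\rho}\mathcal Fe_\rho\chi$. By $TT^*$ and Schur's test,
$$\sum_\rho\|V_\rho f\|_2^2\le\|f\|_2^2\,\max_\rho\sum_{\rho'}\|V_\rho V_{\rho'}^*\|.$$
Every norm on the right is at most $1$. The terms with norm at most $1/L$, and those with $|\rho-\rho'|\le L^{1/d}$, contribute at most $2L^{1/d}+2$. For each remaining term we show that $t=\rho-\rho'$ satisfies $|\Omega-tA|\le L^C|\Omega|$. Proposition 3.3 then finishes the proof.

We have $V_\rho V_{\rho'}^*=1_{W_\rho}\mathcal M1_{W_{\rho'}}$, where $\mathcal M$ is convolution with $\widehat{\chi^2e_t}$. By nonstationary phase, the $L^1$ norm of this kernel outside $B(0,4|t|)$ is $O_m(|t|^{-m})$ for every $m$. As $|t|>L^{1/d}$, this is smaller than any fixed negative power of $L$.

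Split $W_\rho$ and $W_{\rho'}$ according to the translates of $\Omega$, and then into cubes of side $|t|$. Apart from the tail just bounded, each cube interacts with $O(1)$ others. We find sets $\Omega_1,\Omega_2\subset\Omega$ of diameter $O(|t|)$, and vectors $z_1,z_2$, such that
$$\|1_{\Omega_1+z_1}\mathcal M1_{\Omega_2+z_2}\|\ge L^{-C}.$$

The kernel of $\mathcal M$ is
$$\widehat{\chi^2e_t}(\xi_1-\xi_2)=c_t\int\widehat{\chi^2}(\zeta)\,e^{-\pi i|\xi_1-\xi_2-\zeta|^2/t}\,d\zeta,\qquad|c_t|=|t|^{-d/2}.$$
For fixed $\zeta$, the exponential equals $e^{2\pi i\xi_1\cdot\xi_2/t}$ times unimodular functions of $\xi_1$ and of $\xi_2$. Hence $\lambda(\Omega_2/t,\Omega_1)\ge L^{-C}$. By (3.4), $|\Omega_2/t||\Omega_1|\lesssim L^2$. So $(\Omega_2/t,\Omega_1)$ is $L^C$-dual.

Apply Lemma 3.1 to $(A,\Omega)$ and $(\Omega_2/t,\Omega_1)$. It gives $z$ such that $A'=A\cap(\Omega/t+z)$ satisfies
$$|A'|\ge L^{-C}/|\Omega-\Omega|\ge L^{-C}|A|.$$
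Since $tA'\subset\Omega+tz$, (3.1) gives
$$|\Omega-tA|\le\frac{|\Omega-tA'|\,|tA'-tA|}{|tA'|}\le|\Omega-\Omega|\,\frac{|A-A|}{|A'|}\le L^C|\Omega|.\qquad∎$$

## 5. Dispersion from arbitrary thin sets

**Theorem 5.1.** *Let $\mathcal X,\mathcal Y$ be $L$-thin grid sets, $f\in L^2(\mathcal X)$ and $g\in L^2(\mathcal Y)$. With $\eta_1=C/\sqrt d$ and $\eta_2=C/\log d$,*
$$\sum_{\rho\in\mathcal R}\|1_{\mathcal Y}U_\rho f\|_2^2\le L^{\eta_1}\|f\|_2^2,\tag{5.1}$$
$$\sum_{\rho\in\mathcal R}|\langle U_\rho f,g\rangle|\le L^{\eta_2}\|f\|_2\|g\|_2.\tag{5.2}$$

*Proof.* **Pieces.** Suppose a grid set $\mathcal X'\subset\mathcal X$ satisfies $\|1_{\mathcal Y}U_\rho1_{\mathcal X'}\|\ge1/L$ for some $\rho\in\mathcal R$. Then $(\mathcal X',\rho\mathcal Y)$ is $L^C$-dual. By (3.2) and Hölder's inequality, $|\mathcal X'|\ge L^{-C}R^{-d/2}$ and
$$\mathsf E(\mathcal X')\ge b(\mathcal X',\rho\mathcal Y)^4\,|\mathcal X'|^4\,|\rho\mathcal Y|\ge L^{-C}|\mathcal X'|^3.$$
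By Balog–Szemerédi–Gowers, $\mathcal X'$ contains a grid set of measure at least $L^{-C}R^{-d/2}$ with doubling $L^C$. Call this set a *piece*.

Remove pieces from $\mathcal X$ until the remainder $\mathcal X'$ has $\|1_{\mathcal Y}U_\rho1_{\mathcal X'}\|<1/L$ for all $\rho\in\mathcal R$. Treat $\mathcal Y$ in the same way. The remainders satisfy both estimates with constant $1$. We may therefore assume that $\mathcal X$ and $\mathcal Y$ are each disjoint unions of at most $H=L^C$ pieces, denoted by $P$ and $Q$ respectively.

Call $(P,Q,\rho)$ *active* if $\|1_QU_\rho1_P\|\ge1/(H^2L)$. For each $\rho$, any sum of distinct inactive blocks has norm at most $1/L$.

**Distances between pieces.** Put
$$\operatorname{dist}(P,P')=\log\frac{|P-P'|}{(|P||P'|)^{1/2}}.$$
This is symmetric, and it satisfies the triangle inequality by (3.1).

Suppose $(P,Q,\rho)$ and $(P',Q',\rho)$ are active. By Lemma 3.1, some set $W=P\cap(P'+z)$ has $|W|\ge L^{-C}R^{-d}/|Q-Q'|$. By (3.1),
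$$|P-P'|\le\frac{|P-P|\,|P'-P'|}{|W|}\le L^C|Q-Q'|.$$
The roles of the two sides can be exchanged. So there is $r_0=Ck$ such that every piece has distance at most $r_0$ from itself, and any two active triples with the same $\rho$ satisfy
$$|\operatorname{dist}(P,P')-\operatorname{dist}(Q,Q')|\le r_0.\tag{5.3}$$

A *cluster of radius $r\ge r_0$* is a union of pieces of $\mathcal X$, or of $\mathcal Y$, all within distance $r$ of one piece. It has doubling $H^2e^{2r}$. If a cluster $A$ contains a piece $P$ from an active triple $(P,Q,\rho_0)$, then $(A,\rho_0Q)$ is $e^{Cr}$-structured. Proposition 4.1 then applies to $A$ with $e^{Cr}$ in place of $L$. Clusters with no such piece contribute only inactive blocks. We write $f_A=1_Af$.

**Proof of (5.1).** Form a graph on the pieces of $\mathcal X$ by joining those at distance at most $2r_0$. Let $m=\lceil\sqrt d\,\rceil$. We use the standard ball-growing procedure [1].

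Pick a vertex, and let $\mathcal B_i$ be the graph ball of radius $i$ about it. For some $i<m$ we have $\#\mathcal B_{i+1}\le H^{1/m}\#\mathcal B_i$. Keep $\mathcal B_i$ as a cluster, delete $\mathcal B_{i+1}$, and continue in the remaining graph. This round produces pairwise nonadjacent clusters of radius $2mr_0$, which contain at least a proportion $H^{-1/m}$ of the vertices. Repeat with the vertices that were not kept. After at most $H^{1/m}\log H+1$ rounds, every piece has been kept.

Fix one round. By (5.3), each pair $(Q,\rho)$ is active with pieces from at most one cluster of this round. Hence
$$\Big\|1_{\mathcal Y}U_\rho\sum_Af_A\Big\|_2\le\Big(\sum_A\|1_{\mathcal Y}U_\rho f_A\|_2^2\Big)^{1/2}+\frac{\|f\|_2}L,$$
where on the right we retain only clusters containing a piece from an active triple. Square, sum over $\rho$, and apply Proposition 4.1 to each such cluster. The result is at most $L^{Cm/d}\|f\|_2^2$. Adding the rounds by the triangle inequality gives the constant $L^{C/m+Cm/d}\le L^{C/\sqrt d}$.

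**Proof of (5.2).** Now let $m=\lceil\frac12\log_{10}d\rceil$ and $r_i=10^ir_0$. For a piece of either set, let $v_i$ be the number of pieces of that set within distance $r_i$ of it, rounded down to a power of $2$. Call $(v_0,\dots,v_m)$ its *type*.

There are $(\log L)^{O(1)}$ types. So we may assume that $f$ lives on pieces of one type $(v_i)$ and $g$ on pieces of one type $(v_i')$. Choose $i<m$ with
$$v_{i+1}v_{i+1}'\le H^{2/m}v_iv_i'.$$
On each side, choose a maximal family of pieces of the given type with mutual distances greater than $2r_i$. Call these *centres*. Assign each piece of that type to a centre within distance $2r_i$. This gives disjoint clusters $A\subset\mathcal X$ and $B\subset\mathcal Y$. Call $(A,B,\rho)$ active if it contains an active triple of pieces.

If $(A,B,\rho)$ and $(A,B',\rho)$ are active, then by (5.3) the centres of $B$ and $B'$ are within distance $9r_i$. As $B'$ varies, the $r_i$-balls about its centre are disjoint and lie in the $r_{i+1}$-ball about the centre of $B$. Therefore:

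> Each $(A,\rho)$ is active with at most $2H^{2/m}$ clusters $B$. Symmetrically, each $(B,\rho)$ is active with at most $2H^{2/m}$ clusters $A$.

Choose $L_1=L^{C\sqrt d}$ so large that all clusters have doubling $L_1$, that $L_1\ge H^2L$, and that $|\mathcal Y|\le L_1R^{-d/2}$. Put $\mathcal X^+=\bigcup_A(A+A-A)$. By Plünnecke–Ruzsa, $|\mathcal X^+|\le L_1^CR^{-d/2}$.

Fix an active $(A,B,\rho)$ and let $\Pi=|A|^{-1}1_A*1_{A-A}$. Then $1_A\le\Pi\le1_{\mathcal X^+}$ and $\|\hat\Pi\|_1\le L_1^{1/2}$. With $\varphi=U_\rho\Pi U_\rho^*g_B$,
$$\langle U_\rho f_A,g_B\rangle=\langle U_\rho f_A,\varphi\rangle,\qquad\|\varphi\|_2\le\|1_{\mathcal X^+}U_\rho^*g_B\|_2.$$
Conjugating a modulation by $U_\rho$ gives a translation multiplied by a unimodular function. Consequently
$$\|\varphi\|_1\le\|\hat\Pi\|_1\|g_B\|_1\le L_1R^{-d/4}\|g_B\|_2.$$
The set $\Sigma_{A,\rho}=\{|U_\rho f_A|>L_1^{-2}R^{d/4}\|f_A\|_2\}$ has measure at most $L_1^4R^{-d/2}$. Splitting the integral over this set and its complement gives
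$$|\langle U_\rho f_A,g_B\rangle|\le\|1_{\Sigma_{A,\rho}}U_\rho f_A\|_2\,\|1_{\mathcal X^+}U_\rho^*g_B\|_2+L_1^{-1}\|f_A\|_2\|g_B\|_2.$$

Sum over the active triples. The second terms total at most $\|f\|_2\|g\|_2$. For the first terms use Cauchy–Schwarz, the multiplicity bound above, and Proposition 4.1 for each $A$ and each $B$. They total at most
$$2H^{2/m}L_1^{C/d}\|f\|_2\|g\|_2\le L^{C/\log d}\|f\|_2\|g\|_2.$$
The inactive triples contribute at most $\|f\|_2\|g\|_2$. ∎

## 6. Frostman measures

From now on $d$ is so large that $\eta_1,\eta_2\le1/8$. Let $\mu$ be $\alpha$-Frostman and $\nu$ be $\beta$-Frostman, with $\alpha,\beta\in[\frac d2-1,\frac d2+1]$. Define
$$S_\rho f(y)=\int e_\rho(x-y)f(x)\,d\mu(x).$$

**Proposition 6.1.** *Let $\|f\|_{L^2(\mu)}=\|g\|_{L^2(\nu)}=1$ and $B(\rho)=\langle S_\rho f,g\rangle_{L^2(\nu)}$. For $R\ge1$,*
$$\int_R^{2R}\|S_\rho f\|_{L^2(\nu)}^2\,d\rho\lesssim R^{d-\alpha-\beta+6\eta_1},\tag{6.1}$$
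$$\int_R^{2R}|B(\rho)|\,d\rho\lesssim R^{(d-\alpha-\beta)/2+6\eta_2}.\tag{6.2}$$
*If $\alpha=\beta>d/2$ and $p=1+2\eta_2$, then also*
$$\|B\|_{L^p[R,2R]}\lesssim R^{-(\alpha-d/2)/4}.\tag{6.3}$$
*The constants depend only on $d,\alpha,\beta$. The same bounds hold on $[-2R,-R]$.*

*Proof.* Bounded $R$ is trivial, and negative $\rho$ follows by conjugation. It suffices to prove the corresponding bounds for sums over $(\theta+\mathbb Z)\cap[R,2R]$, uniformly in $\theta\in[0,1)$.

Let $\phi_0$ be a real even Schwartz function with $\hat\phi_0=1$ on $B(0,10)$. For small $\varepsilon>0$ put $\phi(x)=R^d\phi_0(Rx)1_{|x|\le R^{\varepsilon-1}}$. By nonstationary phase, $e_\rho*\phi*\phi=e_\rho+O_m(R^{-m})$ on $B(0,2)$ for every $m$.

For $D\in2^{\mathbb Z}$, let $\mu_D$ be the restriction of $\mu$ to the grid cubes whose mass lies in $(\frac12D^{-1}R^{-d/2},D^{-1}R^{-d/2}]$. Only values $D\gtrsim R^{\alpha-d/2}$ occur. Put $f_D=(f\mu_D)*\phi$. By Cauchy–Schwarz,
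$$\|f_D\|_2^2\le\big\|\mu_D*|\phi|\big\|_\infty\|\phi\|_1\lesssim R^{d/2}/D.$$
The function $f_D$ is supported in the union $\mathcal X_D$ of the grid cubes within distance $R^{\varepsilon-1}$ of those carrying $\mu_D$. For $1/R\le r\le4$, the Frostman condition gives
$$|\mathcal X_D\cap B(x,r)|\lesssim R^{d\varepsilon-d}\cdot DR^{d/2}(R^\varepsilon r)^\alpha.$$
So $\mathcal X_D$ is thin with constant $O(DR^{2d\varepsilon+(d/2-\alpha)_+})$.

Define $g_{D'}$ and $\mathcal Y_{D'}$ from $g$ and $\nu$ in the same way. Then
$$B(\rho)=\rho^{-d/2}\sum_{D,D'}\langle U_\rho f_D,g_{D'}\rangle+O_m(R^{-m}).\tag{6.4}$$

For (6.2), take $\varepsilon=1/(2d)$ and apply (5.2) with $L=R^4DD'$. Since $D,D'\gtrsim1/R$, this value of $L$ exceeds both thinness constants and the number of values of $\rho$. We obtain the bound
$$\sum_{D,D'}(DD')^{-1/2}(R^4DD')^{\eta_2}\lesssim R^{(d-\alpha-\beta)/2+6\eta_2}.$$

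For (6.1), take the supremum over $g$ in (6.4). This gives
$$\|S_\rho f\|_{L^2(\nu)}\lesssim R^{-d/4}\sum_{D,D'}D'^{-1/2}\|1_{\mathcal Y_{D'}}U_\rho f_D\|_2+O_m(R^{-m}).$$
Take $\ell^2$ norms in $\rho$ and apply (5.1). We get the same sum as before with $\eta_1/2$ in place of $\eta_2$. Squaring gives (6.1).

For (6.3), take $\varepsilon=(\alpha-d/2)/(12d)$. Fix $D,D'$ and consider the numbers $|\langle U_\rho f_D,g_{D'}\rangle|/(\|f_D\|_2\|g_{D'}\|_2)$. Apply (5.2) to the $n$ largest of them, with $L=nR^{3d\varepsilon}DD'$. The $n$th largest is then at most $n^{\eta_2-1}(R^{3d\varepsilon}DD')^{\eta_2}$. Since $p(1-\eta_2)>1$, their $\ell^p$ norm is $\lesssim(R^{3d\varepsilon}DD')^{\eta_2}$. By (6.4), the $\ell^p$ norm of $B$ is
$$\lesssim R^{3d\varepsilon}\sum_{D,D'}(DD')^{-1/4}+R^{-1}\lesssim R^{-(\alpha-d/2)/4}.\qquad∎$$

### Proof of Theorem 1

**(a)** We treat chains of length $n$; the case $n=1$ is the pinned distance set. Take the constant in the theorem so that $C/\sqrt d\ge6\eta_1$.

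Since $E$ is compact, the measure of the pinned chain set is an upper semicontinuous function of $x$. So the set of pins where it vanishes is Borel. Suppose this set has dimension greater than $d-s+C/\sqrt d$. Rescale so that a portion of it that still has dimension greater than this number lies in the unit ball together with $E$. Frostman's lemma gives a nonzero $\alpha$-Frostman measure $\mu$ on $E$ and a nonzero $\beta$-Frostman measure $\nu$ on the exceptional set, with exponents in our range and
$$2\alpha>d+6\eta_1,\qquad\alpha+\beta>d+6\eta_1.$$

Summing (6.1) over dyadic $R$ gives
$$\int_{\mathbb R}\|S_\rho f\|_{L^2(\nu)}^2\,d\rho\lesssim\|f\|_{L^2(\mu)}^2,$$
and the same bound with $\mu$ in place of $\nu$. Iterating,
$$\int\int_{\mathbb R^n}|S_{\rho_1}\cdots S_{\rho_n}1(x)|^2\,d\rho\,d\nu(x)<\infty.$$
The function $S_{\rho_1}\cdots S_{\rho_n}1(x)$ is the Fourier transform, at $-\rho/2$, of the image of $\mu^n$ under
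$$(x_1,\dots,x_n)\mapsto(|x-x_1|^2,\dots,|x_{n-1}-x_n|^2).$$
For $\nu$-almost every $x$, this nonzero measure therefore has an $L^2$ density. The chain set at such an $x$ has positive measure, which is a contradiction.

**(b)** After rescaling, $E$ supports a nonzero $\alpha$-Frostman measure $\mu$ with $\frac d2+6\eta_2<\alpha\le\frac d2+1$. Apply (6.2) with $\nu=\mu$ and with $f,g$ constant. It shows that the image of $\mu\times\mu$ under $|x-y|^2$ has an integrable Fourier transform. This measure thus has a continuous density, which is not identically zero and is supported on the set of squared distances. ∎

### Proofs of Theorems 2 and 3

In Theorem 2 we may decrease $\alpha$ so that $\alpha\le\frac d2+1$.

For $0<t\le4$, tile $\mathbb R^d$ by cubes $q$ of side $t$. Let $q^*$ be the concentric ball of radius $(2+\sqrt d)t$. The measure $\Lambda_t=\sum_q\mu|_q\times\mu|_{q^*}$ agrees with $\mu\times\mu$ on $\{|x-y|\le2t\}$. Put
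$$B_t(\rho)=\int e_\rho\Big(\frac{x-y}t\Big)\,d\Lambda_t(x,y),$$
so that $|B_t|\lesssim t^\alpha$.

When $q^*$ is rescaled to the unit ball, $\mu|_{q^*}$ becomes $O(t^\alpha)$ times an $\alpha$-Frostman measure. Moreover $\sum_q(\mu(q)\mu(q^*))^{1/2}\lesssim1$. Proposition 6.1 therefore gives
$$\int_{|\rho|\sim\lambda}|B_t(\rho)|\,d\rho\lesssim t^\alpha\lambda^{d/2-\alpha+6\eta_2}\qquad(\lambda\ge1),\tag{6.5}$$
$$\|B_t\|_{L^p(\mathbb R)}+\|B_t\|_{L^2(\mathbb R)}\lesssim t^\alpha\qquad(\alpha>d/2).\tag{6.6}$$

*Theorem 2.* By (6.6) with $t=1$ and the Hausdorff–Young inequality, the squared distance has a density in $L^{p'}$, where $p'=1+1/(2\eta_2)\ge c\log d$. A change of variables gives $\delta\in L^{p'}$. By (6.6) and Plancherel,
$$\int_t^{2t}\delta(r)^2\,r^{1-d}\,dr\lesssim t^{2\alpha-1}\,t^{1-d}=t^{2\alpha-d}.$$
This is summable over dyadic $t\le1$. ∎

*Theorem 3.* The spherical average equals $\iint\hat\sigma(R(x-y))\,d\mu(x)\,d\mu(y)$, where $\sigma$ is surface measure on $S^{d-1}$. Pairs with $|x-y|\le2/R$ contribute $O(R^{-\alpha})$.

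By the standard asymptotics for $\hat\sigma$ and a smooth partition of unity, the rest is a sum, over signs and dyadic $t\in[1/R,4]$, of terms
$$\lambda^{-(d-1)/2}\int a(v)e^{\pm2\pi i\lambda\sqrt v}\,d\Lambda_t(x,y),\qquad\lambda=Rt,\quad v=|x-y|^2/t^2.$$
Here $a$ is supported in $[1/4,4]$ and has uniformly bounded derivatives.

By stationary phase, the Fourier transform of $a(v)e^{\pm2\pi i\lambda\sqrt v}$ is $O(\lambda^{-1/2})$ at frequencies comparable to $\lambda$. Away from those frequencies its $L^1$ norm is $O_m(\lambda^{-m})$. By Fourier inversion and (6.5), each term is
$$\lesssim\lambda^{-d/2}\,t^\alpha\lambda^{d/2-\alpha+6\eta_2}=R^{-\alpha}(Rt)^{6\eta_2}.$$
Summing over $t$ proves the theorem. ∎
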